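# A holomorphic solenoid in the complex projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact, nonsingular, minimal lamination by holomorphic curves in $\mathbb P^2$ with no compact leaf. This answers a question of Ghys and proves a conjecture of Deroin. The construction also splits $\mathbb P^2$ into two Stein open sets whose common boundary is a nonsingular lamination. That boundary is a real-analytic Levi-flat hypersurface outside a set of dimension arbitrarily close to $2$. In the opposite direction, we prove that no lamination of $\mathbb P^2$ carries a diffuse transverse invariant measure. This answers a question of Dujardin.

## 1. Introduction

A *lamination* in a complex surface is a nonempty compact set $X$ with the following structure. Each point of $X$ has a holomorphic chart onto the bidisc $\mathbb D^2$, together with a compact family of holomorphic functions $\mathbb D\to\mathbb D$. Their graphs, the *plaques*, are pairwise disjoint, lie in $X$, and cover a neighbourhood of the point in $X$. Plaques of different charts agree near any common point. Plaques join up to form *leaves*, and $X$ is *minimal* if every leaf is dense. No singular points are allowed.

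Smooth compact curves are laminations. So are smooth compact Levi-flat hypersurfaces, such as the boundary of the disc bundle whose function theory Adachi describes in [A]. That example lies in a ruled surface. The central problem of the subject is whether anything similar exists in $\mathbb P^2$. It has three classical forms.

1. Does $\mathbb P^2$ contain a smooth compact Levi-flat hypersurface?
2. Can a leaf of a holomorphic foliation of $\mathbb P^2$ stay away from the singular set [CLS]?
3. Does $\mathbb P^2$ contain a minimal lamination other than an algebraic curve (Ghys [G]; see also [Z])?

### Previous results

In $\mathbb P^n$ with $n\ge3$ there are no real-analytic or smooth compact Levi-flat hypersurfaces, by Lins Neto [L] and Siu [S]. For $n=2$, curvature restrictions are known [AB]. Nontrivial laminations by curves exist in higher-dimensional projective spaces [G, FSW]. The invariant Levi-flat sets in $\mathbb P^2$ constructed in [AR] are singular.

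The closest result to (3) is due to Deroin [D1, D2]. He constructed minimal laminations of $\mathbb P^2$ that are holomorphic for almost complex structures arbitrarily close to the standard one. He conjectured in [D1] that a holomorphic example exists which is minimal, has totally disconnected transversals, and has a loop with hyperbolic holonomy. The prevailing expectation, recorded in Dujardin's ICM survey [Du, §1], was that no nontrivial lamination exists.

The preprint [DK] announces an example with totally geodesic leaves. Such leaves are projective lines, and any two lines meet, so that statement cannot hold for a nontrivial lamination in the above sense.

Even the case of laminations with a diffuse transverse invariant measure was open [Du, Question 1.4]. These had been excluded when the holonomy is Lipschitz (Fornæss–Sibony [FS]; see also Kaufmann [K]), and when the associated current has a self-intersection in the sense of pluripotential theory.

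### New results

**Theorem A.** *For every $\delta>0$ there is a minimal lamination $\Lambda\subset\mathbb P^2$ with no compact leaf and with Hausdorff dimension less than $2+\delta$. It is locally bi-Lipschitz equivalent to the product of a disc and a Cantor set. One of its leaves contains a loop whose holonomy is a strict contraction.*

**Corollary.** *Every smooth complex projective surface contains a minimal lamination with no compact leaf.*

**Theorem B.** *One can choose $\Lambda$ in Theorem A together with a partition $\mathbb P^2=\Omega\sqcup M\sqcup\Omega'$ such that:*

* *$\Omega$ and $\Omega'$ are nonempty Stein open sets, and $\partial\Omega=\partial\Omega'=M$;*
* *$M$ is a lamination containing $\Lambda$, of finite three-dimensional Hausdorff measure;*
* *$M\setminus\Lambda$ is a real-analytic Levi-flat hypersurface, dense in $M$.*

**Theorem C.** *No lamination of $\mathbb P^2$ carries a nonzero transverse invariant measure without atoms. Equivalently, there is no nonzero diffuse uniformly laminar closed positive current on $\mathbb P^2$.*

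Theorem C assumes no transverse regularity.

We do not settle (1) or (2). The set $M$ is not a manifold along $\Lambda$, and we do not claim that $\Lambda$ is tangent to a holomorphic foliation. Theorems A and B do show that a nonexistence proof for (1) or (2) must use more than a Lipschitz laminated structure and the Steinness of the complement.

### The idea of the construction

For small $\varepsilon>0$ consider the projective automorphism of order three
$$\sigma[x_0:x_1:x_2]=[x_1:x_2:\varepsilon x_0].$$
In the affine coordinates $(u,v)=[1:u:v]$ it is $\sigma(u,v)=(v/u,\varepsilon/u)$.

The solid torus $Y=\{|u|=1,\ |v|\le1\}$ is a union of vertical discs. Its image $\sigma Y=\{|u|\le1,\ |v|=\varepsilon\}$ is a union of horizontal discs, whose boundaries lie in the interior of $Y$. Thus $Y,\sigma Y,\sigma^2Y$ form a pinwheel, in which each solid torus ends on the interior of another.

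For large $m$, the shear $(u,w)\mapsto(u,w+u^{m+1})$ is exponentially close to the identity on compact subsets of $\{|u|<1\}$. Near $|u|=1$ it bends the horizontal discs so that they continue along $Y$. Since the shear is injective, they remain disjoint. We repeat this forever around the pinwheel. To remove the exponentially small errors we correct the ambient maps rather than the individual curves, which preserves disjointness.

Several ingredients have precedents. Adding a high power of $u$ is the Riemann–Hilbert device of Forstnerič–Globevnik [FG] and Poletsky [P]. The correction is a nonlinear Cartan splitting in the spirit of Forstnerič [F]. The abstract lamination is modelled on Sullivan's solenoid, as in [D1], and on the solenoids of Hénon maps [HO]. No results from these papers are needed below.

### Conventions for §§2–4

Fix an integer $s\ge1$. Let $m$ be a sufficiently large integer, depending on $s$, and put
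$$\varepsilon=m^{-s}.$$
Constants $C$, and the constants implicit in $O(\cdot)$ and $\asymp$, are independent of $m$. A quantity is *negligible* if it is $O(\theta^m)$ for some fixed $\theta<1$. It remains negligible after multiplication by fixed powers of $m$ and $1/\varepsilon$. We use the maximum norm on $\mathbb C^2$ and supremum norms for maps.

## 2. An exact gluing

Put
$$S(u,w)=(u,w+u^{m+1}),\qquad g=\sigma\circ S.$$
Then $g:\mathbb C^*\times\mathbb C\to\mathbb C\times\mathbb C^*$ is biholomorphic, with
$$g(u,w)=\Big(u^m+\frac wu,\ \frac\varepsilon u\Big),\qquad
g^{-1}(u,w)=\Big(\frac\varepsilon w,\ \frac{\varepsilon u}{w}-\Big(\frac\varepsilon w\Big)^{m+1}\Big).$$
Define
$$A=\{\tfrac1{12}<|u|^m<\tfrac72,\ |w|<2\varepsilon\},\qquad B=\{|u|^m<0.45,\ |w|<2\varepsilon\}.$$
On $A$ we have $|u|=1+O(1/m)$.

**Proposition 1.** *There are injective holomorphic maps $\Psi:B\to\mathbb C^2$ and $h:A\to\mathbb C^2$ such that $\Psi-S$, $h-g$ and their first derivatives are negligible, $h(A\cap B)\subset B$, and*
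$$\Psi\circ h=\sigma\circ\Psi\quad\text{on }A\cap B.\tag{2.1}$$

*Proof.* We use the larger domains
$$A^+=\{\tfrac1{16}<|u|^m<4,\ |w|<3\varepsilon\},\qquad B^+=\{|u|^m<\tfrac12,\ |w|<3\varepsilon\},$$
and put $N=A^+\cap B^+$. Let $\mathcal X$ be the Banach space of bounded holomorphic maps $B^+\to\mathbb C^2$ divisible by $u^m$. Let $\mathcal Y$ be the Banach space of bounded holomorphic maps $A^+\to\mathbb C^2$.

*Step 1: a linear splitting.* Let $f:N\to\mathbb C^2$ be bounded and holomorphic. Expand
$$F=u^{-m}f=\sum_{n\in\mathbb Z}F_n(w)u^n=F_++F_-,$$
where $F_+$ contains the terms with $n\ge0$. We have $\|F\|\le16\|f\|$. On $|u|^m=1/4$, Cauchy's inequalities give $|F_nu^n|\le2^{-|n|/m}\|F\|$.

Hence $|F_+|\le2m\|F\|$ where $|u|^m\le1/4$, and $|F_-|\le2m\|F\|$ where $|u|^m\ge1/4$. Since $F=F_++F_-$ on $N$, the bound $(2m+1)\|F\|$ holds for $F_+$ on $B^+$ and for $F_-$ on $A^+$. The linear operators $Pf=u^mF_+\in\mathcal X$ and $Qf=-u^mF_-\in\mathcal Y$ therefore satisfy
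$$f=Pf-Qf\ \text{ on }N,\qquad \|P\|,\|Q\|\le Cm.\tag{2.2}$$

*Step 2: the error term.* The domain
$$N'=\{\tfrac1{32}<|u|^m<0.55,\ |w|<4\varepsilon\}$$
contains the $c\varepsilon$-neighbourhood of $N$ for an absolute constant $c>0$, because $\varepsilon\le1/m$. Moreover
$$g(N')\subset W:=\{|u|\le0.6,\ \varepsilon\le|w|\le2\varepsilon\}\subset B^+.$$
For $a\in\mathcal X$ put $\Psi_a=S\circ(\mathrm{id}+a)$. The Schwarz lemma gives $|a(u,w)|\le2|u|^m\|a\|$. Thus, if $\|a\|,\|a'\|\le1$, then on $W$
$$|\Psi_a-\mathrm{id}|\le C(0.6)^m,\qquad|\Psi_a-\Psi_{a'}|\le C(0.6)^m\|a-a'\|.$$
On the ball of radius $\varepsilon/m$ about any point of $W$ we have $|\varepsilon/w|\le(1-1/m)^{-1}$, and therefore $\|Dg^{-1}\|\le Cm/\varepsilon$. It follows that
$$E_a=g^{-1}\circ\Psi_a\circ g-\mathrm{id}$$
is holomorphic on $N'$, with
$$\|E_a\|\le\frac{Cm}\varepsilon(0.6)^m,\qquad\|E_a-E_{a'}\|\le\frac{Cm}\varepsilon(0.6)^m\|a-a'\|.\tag{2.3}$$
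By Cauchy's inequalities, $\|DE_a\|\le Cm\varepsilon^{-2}(0.6)^m$ on the $c\varepsilon/2$-neighbourhood of $N$.

*Step 3: the fixed point.* On the closed ball $\|a\|,\|b\|\le(2/3)^m$ of $\mathcal X\times\mathcal Y$, consider the map
$$(a,b)\longmapsto(Pf,Qf),\qquad f=E_a\circ(\mathrm{id}+b)|_N.$$
By (2.2) and Step 2, both its size and its Lipschitz constant are at most $Cm^2\varepsilon^{-2}(0.6)^m$. For large $m$ it is a contraction of the ball into itself. Its fixed point satisfies $a-b=E_a\circ(\mathrm{id}+b)$, that is,
$$\mathrm{id}+a=g^{-1}\circ\Psi_a\circ g\circ(\mathrm{id}+b)\quad\text{on }N.$$
Set $\Psi=\Psi_a$ and $h=g\circ(\mathrm{id}+b)$. Applying $g=\sigma\circ S$ to this identity gives (2.1).

The derivative of $S$ is $O(m)$ within distance $(2/3)^m$ of $B^+$, and the same holds for $g$ and $A^+$. So $\Psi-S$ and $h-g$ are negligible. Cauchy's inequalities give the same for their derivatives on $B$ and $A$. The formula for $g$ then shows that $h(A\cap B)\subset B$.

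Finally, suppose $p+b(p)=q+b(q)$ with $p,q\in A$. Then $|p-q|$ is negligible, so $\|Db\|<1$ on the segment $[p,q]$, and hence $p=q$. The same argument applies to $\mathrm{id}+a$ on $B$. As $g$ and $S$ are injective, so are $h$ and $\Psi$. ∎

Both maps are biholomorphic onto their open images. Define
$$U=\{\tfrac18<|u|<2,\ |w|<2\varepsilon\}\cup\{|u|<2,\ |w|<\tfrac34\varepsilon\},\qquad V=U\cap\{|u|^m<0.4\}.$$
Then $A\subset U$ and $V\subset B$. Our laminations will lie in the union of the three open sets $\sigma^j\Psi(V)\subset\mathbb P^2$. The next lemma says that these overlap only as prescribed by (2.1).

**Lemma 2.** *If $p,q\in V$ and $\Psi(p)=\sigma\Psi(q)$, then $q\in A$ and $p=h(q)$.*

*Proof.* Let $(u,w)\in V$ and write $\Psi(u,w)=(\tilde u,\tilde v)$. Up to a negligible error this is $(u,w+u^{m+1})$. Hence $|\tilde u|<1$, and
$$|\tilde v|>\varepsilon\quad\Longrightarrow\quad|u|>\tfrac18,\qquad\tilde v/\tilde u=u^m+O(\varepsilon),\qquad|\tilde v|<|\tilde u|.\tag{2.4}$$
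Indeed, if $|u|\le1/8$ then $|w|<3\varepsilon/4$ and $u^{m+1}$ is negligible, so $|\tilde v|<\varepsilon$. The other two conclusions follow from the first and from $|u|^m<0.4$.

Now write $\Psi(p)=(u_1,v_1)$ and $\Psi(q)=(u_2,v_2)$. The hypothesis is $[1:u_1:v_1]=[u_2:v_2:\varepsilon]$. So $u_2\ne0$ and $|v_1|=\varepsilon/|u_2|>\varepsilon$. By (2.4) for $p$, we have $|u_1|\ge1/8-o(1)$ and $|v_1|<|u_1|$.

Therefore $|v_2|=\varepsilon|u_1|/|v_1|>\varepsilon$, and (2.4) applies to $q=(u,w)$ as well. It gives
$$u^m=v_2/u_2+O(\varepsilon)=u_1+O(\varepsilon).$$
Thus $|u|^m>1/12$ and $q\in A$. By (2.1), $\Psi(h(q))=\Psi(p)$, and $\Psi$ is injective. ∎

## 3. An invariant family of disjoint curves

Consider the vertical strips
$$\Sigma=\{z:\tfrac18<|e^z|<2\},\qquad\Sigma_0=\{\zeta:\tfrac1{10}\le|e^{m\zeta}|\le3\}.$$
The thin strip $\Sigma_0$ lies in $\Sigma$, at distance at least $1/2$ from $\partial\Sigma$. By Proposition 1, on $A$ we can write
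$$h(e^\zeta,w)=\big(\exp(m\zeta+\eta(\zeta,w)),\ \varepsilon e^{-\zeta}+\nu(\zeta,w)\big).$$
Here $\eta$ and $\nu$ are holomorphic and $2\pi i$-periodic in $\zeta$. The functions $\nu$ and $\eta-\log(1+we^{-(m+1)\zeta})$ are negligible, together with their first derivatives. Since $|e^{(m+1)\zeta}|\asymp1$,
$$\eta=O(\varepsilon),\qquad\partial_\zeta\eta=O(m\varepsilon),\qquad\partial_w\eta=e^{-(m+1)\zeta}+O(\varepsilon).\tag{3.1}$$

Let $\mathcal G$ be the complete metric space of holomorphic functions $\varphi$ on $\Sigma$ with $\|\varphi\|\le3\varepsilon/2$. The *curve of* $\varphi$ is $z\mapsto(e^z,\varphi(z))$. Cauchy's inequality gives $\varphi'=O(\varepsilon)$ on $\Sigma_0$.

For $z\in\Sigma$, the map $\zeta\mapsto(z-\eta(\zeta,\varphi(\zeta)))/m$ sends $\Sigma_0$ into its interior and has derivative $O(\varepsilon)$. Hence the equation
$$m\zeta+\eta(\zeta,\varphi(\zeta))=z\tag{3.2}$$
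has a unique solution $\zeta=\zeta_\varphi(z)\in\Sigma_0$. By the implicit function theorem it is holomorphic in $z$, and in any parameter on which $\varphi$ depends holomorphically. It satisfies
$$\zeta_\varphi(z)=z/m+O(\varepsilon/m),\qquad|\zeta_\varphi'|\le2/m.\tag{3.3}$$
For $j\in\mathbb Z$ define $\Gamma_j\varphi$ by
$$h(e^\zeta,\varphi(\zeta))=(e^z,\Gamma_j\varphi(z)),\qquad\zeta=\zeta_\varphi(z+2\pi ij).\tag{3.4}$$
Also put $\mathsf T\varphi(z)=\varphi(z+2\pi i)$.

**Lemma 3.** *Uniformly for $\varphi,\psi\in\mathcal G$, $j\in\mathbb Z$ and $z\in\Sigma$:*

*(a) $\Gamma_j\varphi(z)=\varepsilon e^{-(z+2\pi ij)/m}+O(\varepsilon^2/m)$. In particular $|\Gamma_j\varphi|=\varepsilon(1+O(1/m))$ and $\Gamma_j\varphi\in\mathcal G$.*

*(b) With $\zeta=\zeta_\varphi(z+2\pi ij)$,*
$$|\Gamma_j\varphi(z)-\Gamma_j\psi(z)|\asymp\frac\varepsilon m\,|\varphi(\zeta)-\psi(\zeta)|.$$

*(c) $\mathsf T\Gamma_j=\Gamma_{j+1}$ and $\Gamma_{j+m}=\Gamma_j\mathsf T$.*

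*Proof.* Part (a) follows from (3.3). The first identity in (c) is the definition. The second follows from $\zeta_\varphi(z+2\pi im)=\zeta_{\mathsf T\varphi}(z)+2\pi i$, which holds by uniqueness in (3.2).

For (b), put $\tilde\zeta=\zeta_\psi(z+2\pi ij)$, $\Delta\zeta=\zeta-\tilde\zeta$ and $\Delta w=\varphi(\zeta)-\psi(\tilde\zeta)$. Subtract the two equations (3.2) and vary one argument of $\eta$ at a time. By (3.1),
$$m(1+O(\varepsilon))\,\Delta\zeta+\big(e^{-(m+1)\zeta}+O(\varepsilon)\big)\Delta w=0.$$
Thus $|\Delta\zeta|\asymp|\Delta w|/m$. Since $\Delta w=\varphi(\zeta)-\psi(\zeta)+O(\varepsilon|\Delta\zeta|)$, we also have $|\Delta w|\asymp|\varphi(\zeta)-\psi(\zeta)|$. Finally,
$$\Gamma_j\varphi(z)-\Gamma_j\psi(z)=\varepsilon(e^{-\zeta}-e^{-\tilde\zeta})+\nu(\zeta,\varphi(\zeta))-\nu(\tilde\zeta,\psi(\tilde\zeta)).$$
The first term has modulus $\asymp\varepsilon|\Delta\zeta|$. The rest is a negligible multiple of $|\Delta w|$. ∎

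By (b), every $\Gamma_j$ contracts $\mathcal G$ by a factor at most
$$\lambda=C\varepsilon/m.$$
For a word $J=j_0\dots j_{k-1}$ in the letters $0,\dots,m-1$, put $\Gamma_J=\Gamma_{j_0}\cdots\Gamma_{j_{k-1}}$. For an $m$-adic integer $n=\sum n_im^i\in\mathbb Z_m=\varprojlim\mathbb Z/m^k\mathbb Z$, put
$$\varphi_n=\lim_{k\to\infty}\Gamma_{n_0}\cdots\Gamma_{n_{k-1}}(0).$$
The limit is unchanged if $0$ is replaced by another element of $\mathcal G$. It depends continuously on $n$.

Let $E$ be a compact, possibly empty, subset of $\{|c|\le\varepsilon/2\}$. Regard its points as constant functions, and define
$$\mathcal F_E=\{\varphi_n:n\in\mathbb Z_m\}\cup\{\Gamma_Jc:\ c\in E,\ J\text{ a finite, possibly empty, word}\}.$$
We call the digit sequence of $n$, or the pair $(J,c)$, the *address* of the function. By construction,
$$\mathcal F_E=E\cup\bigcup_{j=0}^{m-1}\Gamma_j\mathcal F_E.\tag{3.5}$$

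The family $\mathcal F_E$ is compact. Indeed, any sequence of addresses has a subsequence in which either the word is fixed and the constants converge, or longer and longer initial segments stabilise.

By Lemma 3(c), $\mathsf T$ acts on addresses by adding $1$ with carry, and it fixes constants. Thus
$$\mathsf T\varphi_n=\varphi_{n+1},\qquad\mathsf T\mathcal F_E=\mathcal F_E.\tag{3.6}$$

**Lemma 4.** *The difference $D$ of two functions with distinct addresses has no zero on $\Sigma$, and*
$$|D'(z)/D(z)|\le L/\operatorname{dist}(z,\partial\Sigma)\tag{3.7}$$
*for a constant $L$ independent of $m$ and of the addresses.*

*Proof.* Suppose $f$ is holomorphic on $\Sigma$ and $|f|\asymp\kappa$ for a number $\kappa>0$. The gradient estimate for the bounded harmonic function $\log(|f|/\kappa)$ gives
$$|f'/f|\le C_0/\operatorname{dist}(z,\partial\Sigma).\tag{3.8}$$
Choose $C_0$ large enough for all the uses below, and put $L=2C_0$. We argue by induction on the length of the common initial word of the two addresses.

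If this length is zero, there are three cases.

* Both functions are constants. Then $D$ is a nonzero constant.
* One is a constant in $E$ and the other is some $\Gamma_j\varphi$. Then $|D|\asymp\varepsilon$ by Lemma 3(a).
* They are $\Gamma_j\varphi$ and $\Gamma_k\psi$ with distinct letters $j,k$. Then $|D|\asymp\varepsilon|e^{2\pi i(j-k)/m}-1|$ by Lemma 3(a), since this quantity is at least $4\varepsilon/m$.

In each case (3.8) applies.

For the inductive step, suppose that $D=\varphi-\psi$ has no zero and satisfies (3.7). By Lemma 3(b),
$$D_1(z):=\Gamma_j\varphi(z)-\Gamma_j\psi(z)=f(z)\,D(\zeta_\varphi(z+2\pi ij)),$$
where $f$ is holomorphic and $|f|\asymp\varepsilon/m$. So $D_1$ has no zero. Using (3.3), (3.8) and $\operatorname{dist}(z,\partial\Sigma)\le2$, we obtain
$$\Big|\frac{D_1'}{D_1}\Big|\le\frac{C_0}{\operatorname{dist}(z,\partial\Sigma)}+\frac{4L}m\le\frac{C_0+8L/m}{\operatorname{dist}(z,\partial\Sigma)}.$$
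This gives (3.7) for $m\ge16$. ∎

Define
$$K_E=\{(e^z,\varphi(z)):z\in\Sigma,\ \varphi\in\mathcal F_E\}\cup\big(\{|u|<2\}\times E\big).$$
Over a small disc in $\{1/8<|u|<2\}$, choose a branch $z=\log u$. By (3.6) and Lemma 4, the part of $K_E$ over this disc is the disjoint union of the graphs of the compact family $\mathcal F_E$. In $\{|w|<3\varepsilon/4\}$, the set $K_E$ is just $\{|u|<2\}\times E$. So $K_E$ is closed in $U$ and has the local structure of a lamination.

**Lemma 5.** *Let $p\in A$ with $h(p)\in U$. Then $p\in K_E$ if and only if $h(p)\in K_E$. In that case $h$ maps the germ of the plaque at $p$ onto the germ of the plaque at $h(p)$.*

*Proof.* The second coordinate of $h(p)$ has modulus $\varepsilon(1+o(1))$. Since $h(p)\in U$, its first coordinate lies in $\{1/8<|u|<2\}$.

Suppose $p=(e^\zeta,\varphi(\zeta))$ with $\varphi\in\mathcal F_E$, and define $z$ by (3.2). Then $z\in\Sigma$ and $\zeta\in\Sigma_0$, so $\zeta=\zeta_\varphi(z)$. By (3.4), $h$ maps the curve of $\varphi$ near $p$ onto the curve of $\Gamma_0\varphi$ near $h(p)$.

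Conversely, if $h(p)\in K_E$, then by (3.5) it lies on the curve of some $\Gamma_j\varphi$ with $\varphi\in\mathcal F_E$. By (3.4), $h(p)=h(q)$ for some $q\in K_E\cap A$. Injectivity gives $p=q$. ∎

## 4. The laminations

**Proposition 6.** *The set*
$$X_E=\bigcup_{j=0}^2\sigma^j\Psi(K_E\cap V)$$
*is a lamination in $\mathbb P^2$. For each $j$,*
$$X_E\cap\sigma^j\Psi(V)=\sigma^j\Psi(K_E\cap V).\tag{4.1}$$

*Proof.* By symmetry it suffices to prove (4.1) for $j=0$. Suppose $\Psi(p)=\sigma^k\Psi(q)$ with $p\in V$ and $q\in K_E\cap V$. If $k=0$, then $p=q$. If $k=1$, Lemma 2 gives $p=h(q)$. If $k=2$, then $\Psi(q)=\sigma\Psi(p)$ and Lemma 2 gives $q=h(p)$. In every case $p\in K_E$, by Lemma 5. This proves (4.1).

Thus $X_E$ has the required local structure in each of the open sets $\sigma^j\Psi(V)$. The changes of chart are restrictions of $h^{\pm1}$, so the plaques are compatible by Lemma 5.

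It remains to prove compactness. The set
$$F=\{(u,w)\in K_E:\ |u|^m\le\tfrac13,\text{ and }(|u|\ge\tfrac14\text{ or }w\in E)\}$$
is a compact subset of $V$. Let $p=(u,w)\in(K_E\cap V)\setminus F$. There are two cases.

* Suppose $1/3<|u|^m<0.4$. Then $p\in A\cap B$, and the first coordinate of $h(p)$ has modulus between $0.3$ and $0.45$. By Lemma 5, $h(p)\in F$. By (2.1), $\Psi(p)\in\sigma^{-1}\Psi(F)$.
* Suppose $1/8<|u|<1/4$ and $w\notin E$. By (3.4) and (3.5), $p=h(q)$ for some $q=(u',w')\in K_E\cap A$. Since $|u'|^m=|u|+O(\varepsilon)<1/3$, we have $q\in F$. By (2.1), $\Psi(p)\in\sigma\Psi(F)$.

Therefore $X_E=\bigcup_j\sigma^j\Psi(F)$, which is compact. ∎

### Proof of Theorem A

Let $\Lambda=X_\emptyset$. By (4.1), $\Lambda$ is locally biholomorphic to the union of the graphs of the $\varphi_n$ over a disc relatively compact in $\Sigma$.

*Local structure.* For fixed $z_0$, the map $n\mapsto\varphi_n(z_0)$ is continuous and injective on $\mathbb Z_m$, so its image is a Cantor set. Integrating (3.7) shows that $|\varphi_n(z)-\varphi_{n'}(z)|$ is comparable to $|\varphi_n(z_0)-\varphi_{n'}(z_0)|$, uniformly in $n,n'$ and locally uniformly in $z$. The derivatives $\varphi_n'$ are locally uniformly bounded. Hence
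$$(z,\varphi_n(z_0))\longmapsto(z,\varphi_n(z))$$
is locally bi-Lipschitz.

*Minimality.* Let $\Lambda'\subset\Lambda$ be a nonempty closed union of leaves. The part of the curve of $\varphi_n$ lying in $V$ is parametrised by a strip, so its image under $\sigma^j\Psi$ lies in a single leaf. Let $N_j$ be the set of $n$ for which this leaf lies in $\Lambda'$.

The set $N_j$ is closed. By (3.6) it is invariant under $n\mapsto n\pm1$. Since $\mathbb Z$ is dense in $\mathbb Z_m$, each $N_j$ is either empty or all of $\mathbb Z_m$. At least one is nonempty, and consecutive sets $\sigma^j\Psi(K_\emptyset\cap V)$ meet by (2.1). So all three equal $\mathbb Z_m$, and $\Lambda'=\Lambda$.

A compact leaf would therefore be all of $\Lambda$. This is impossible, because a leaf contains only countably many plaques of a chart.

*Dimension.* The family $\{\varphi_n\}$ is covered by $m^k$ subsets of $\mathcal G$ of diameter at most $3\varepsilon\lambda^k$. Over a compact disc, the union of the graphs is therefore covered by $O(m^k\lambda^{-2k})$ balls of radius $O(\lambda^k)$. Thus
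$$\dim_H\Lambda\le2+\frac{\log m}{\log(1/\lambda)}=2+\frac1{s+1}+o(1)\qquad(m\to\infty).\tag{4.2}$$
Choose $s$ with $1/(s+1)<\delta$, and then take $m$ large. We may also assume that the bound in (4.2) is less than $3$.

*A contracting loop.* Let $z_0=-(\log4)/m$ and $q=(e^{z_0},\varphi_0(z_0))$. Since $\Gamma_0\varphi_0=\varphi_0$, we have $h(q)=(e^{z_1},\varphi_0(z_1))$ with $z_1=-\log4+O(\varepsilon)$. The segment from $z_1$ to $z_0$ gives a leafwise path $\gamma$ from $\sigma\Psi(q)$ to $\Psi(q)$. The paths $\gamma,\sigma^{-1}\gamma,\sigma^{-2}\gamma$ together form a loop.

At each of the three junctions, the change of chart sends $\varphi_n$ to $\Gamma_0\varphi_n=\varphi_{mn}$. So the holonomy of the loop is $\varphi_n(z_1)\mapsto\varphi_{m^3n}(z_1)$. Lemmas 3(b) and 4 give
$$|\varphi_{mn}(z_1)-\varphi_{mn'}(z_1)|\asymp\frac\varepsilon m\,|\varphi_n(z_1)-\varphi_{n'}(z_1)|.$$
The holonomy therefore contracts distances by a factor $\asymp(\varepsilon/m)^3$. ∎

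### Proof of Theorem B

Let $E_0=\{|c|=\varepsilon/2\}$ and $E_1=\{|c|\le\varepsilon/2\}$. Put
$$M=X_{E_0},\qquad\Omega=X_{E_1}\setminus M,\qquad\Omega'=\mathbb P^2\setminus X_{E_1}.$$
Then $M$ is a lamination containing $\Lambda$. By (4.1), we may study all these sets in $V$.

For each word $J$, the map $H_J(z,c)=(z,\Gamma_Jc(z))$ is holomorphic on $\Sigma\times\{|c|<\varepsilon\}$. It is injective by Lemma 3(b), hence biholomorphic onto its image. If $J$ has length $k$, then $\Gamma_Jc$ is within $3\varepsilon\lambda^k$ of $\mathcal F_\emptyset$.

Consequently only finitely many words contribute to $K_{E_1}$ near a point of $K_{E_1}\setminus K_\emptyset$. By Lemma 4, just one contributes in a sufficiently small neighbourhood. In local holomorphic coordinates $(z,c)$, the sets $\Omega$, $M$, $\Omega'$ are then
$$\{|c|<\varepsilon/2\},\qquad\{|c|=\varepsilon/2\},\qquad\{|c|>\varepsilon/2\}.$$
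For the empty word we use the coordinates $(u,w)$ instead.

It follows that $\Omega$ is open and that $M\setminus\Lambda$ is a real-analytic Levi-flat hypersurface contained in $\partial\Omega\cap\partial\Omega'$. This hypersurface is dense in $M$, since $\varphi_n=\lim\Gamma_{n_0}\cdots\Gamma_{n_{k-1}}c$ for $c\in E_0$. Hence $\partial\Omega=\partial\Omega'=M$.

Over a compact disc $\Delta\subset\Sigma$, the map $H_J$ has derivative $O(1)$ in $z$ and $O(\lambda^k)$ in $c$. So $H_J(\Delta\times E_0)$ has three-dimensional measure $O(\lambda^k)$. The sum over all words converges because $m\lambda=C\varepsilon<1$. Since $\dim_H\Lambda<3$, the set $M$ has finite three-dimensional measure.

Finally, in a chart for $M$ with plaques $w=f(z)$, the function $\sup_f(-\log|w-f(z)|)$ is continuous and plurisubharmonic off $M$, and tends to $+\infty$ at $M$. Thus $\Omega$ and $\Omega'$ are locally pseudoconvex. By the theorem of Fujita and Takeuchi [Fu, T], every locally pseudoconvex proper open subset of $\mathbb P^n$ is Stein. ∎

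### Proof of the Corollary

Let $Z$ be a smooth projective surface. Choose a finite morphism $\pi:Z\to\mathbb P^2$, and a reduced curve $R\subset\mathbb P^2$ outside which $\pi$ is unramified.

Let $\mathbb F$ be the manifold of pairs consisting of a point of $\mathbb P^2$ and a line through it. It has real dimension $6$. Let $\widehat\Lambda\subset\mathbb F$ consist of the points of $\Lambda$ with their tangent lines. By Cauchy's inequalities, the covering argument for (4.2) also applies to the graphs of $(\varphi_n,\varphi_n')$. So $\dim_H\widehat\Lambda<3$. Let $\widehat R$ consist of the tangent flags of $R$ and all flags based at its singular points. This is a complex curve.

The group $G=\mathrm{PGL}_3(\mathbb C)$ has real dimension $16$ and acts transitively on $\mathbb F$. So $(\gamma,\xi)\mapsto(\xi,\gamma\xi)$ is a submersion $G\times\mathbb F\to\mathbb F\times\mathbb F$ with fibres of dimension $10$. The preimage of $\widehat\Lambda\times\widehat R$ has Hausdorff dimension less than $15$, and cannot project onto $G$. Hence some translate $\gamma\Lambda$ misses the singular points of $R$ and is transverse to $R$.

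Over a smooth point of $R=\{x=0\}$, the map $\pi$ has the local form $(x,y)\mapsto(x^k,y)$. Disjoint plaques $y=f(x)$ pull back to disjoint plaques $y=f(x^k)$. Thus $\pi^{-1}(\gamma\Lambda)$ is a lamination. A compact leaf would map onto a compact leaf of $\gamma\Lambda$, so there is none. Any minimal nonempty closed union of its leaves has the required properties. ∎

## 5. Proof of Theorem C

This section is independent of §§2–4. The idea is to cut off the logarithmic potential of the transverse measure at a variable radius, chosen so that the enclosed mass is constant.

Suppose that a lamination $X\subset\mathbb P^2$ has a nonzero transverse invariant measure $\mu$ without atoms. This is a family of finite measures on the sets of plaques of the charts, preserved by changes of chart. It defines a nonzero closed positive current, given locally by
$$T=\int[P]\,d\mu(P).$$

Let $\rho(x,y)=|x\wedge y|/(|x||y|)$ be the chordal distance, computed with Euclidean norms in homogeneous coordinates. Let $\omega=dd^c\log|x|$ be the Fubini–Study form. Choose finitely many charts, with relatively compact open subsets $U_i$ that cover $X$, such that the plaques of the $i$-th chart cover $X\cap U_i$.

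By Cauchy's inequalities and the tubular neighbourhood theorem, there is $r_0\in(0,1/e)$ with the following properties.

* If $B(x,r_0)$ meets $X$, then $B(x,2r_0)$ lies in some $U_i$.
* Each plaque $P$ of such a chart has connected or empty intersection with $B(x,r_0)$.
* If $\rho(x,P)<r_0$, then $\rho(\cdot,P)^2$ is smooth near $x$, with derivatives bounded uniformly in $x$ and $P$.

The pieces of plaques meeting $B(x,r_0)$, and the measure $\mu$ on them, are then independent of the chart. All integrals in $P$ below are over these plaques. Put
$$\phi_P(x)=-\log\rho(x,P)\in(1,+\infty].$$

**Lemma 7.** *(a) Where $0<\rho(\cdot,P)<r_0$, we have $dd^c\phi_P\ge\omega$.*

*(b) Let $x$ lie on a plaque $L$, and let $P,Q\ne L$ be plaques within distance $r_0$ of $x$. For differentials restricted to $T_xL$,*
$$|d\phi_P|\le C\phi_P(x).$$
*If moreover $|\phi_P(x)-\phi_Q(x)|\le1$, then*
$$|d\phi_P-d\phi_Q|\le C.$$
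*The constant $C$ depends only on the lamination and the chosen charts.*

*Proof.* (a) This is a case of Takeuchi's inequality [T], and has a short direct proof. Fix $x_0$. After a unitary change of coordinates, its nearest point on $P$ is the origin, $P=\{w=f(z)\}$ with $f(0)=f'(0)=0$, and $x_0=(0,w_0)$. Comparing $x=(z,w)$ with $(z,f(z))$ gives
$$\rho(x,P)\le\frac{|w-f(z)|\sqrt{1+|z|^2}}{\sqrt{1+|z|^2+|w|^2}\,\sqrt{1+|z|^2+|f(z)|^2}}\le\frac{|w-f(z)|}{\sqrt{1+|z|^2+|w|^2}},$$
with equality at $x_0$. So $\phi_P$ is touched from below at $x_0$ by a smooth function whose $dd^c$ is $\omega$.

(b) In a chart write $P=\{w=f_P(z)\}$ and $v=w-f_P(z)$. Taylor's formula gives
$$\rho(\cdot,P)^2=a_P(z)|v|^2+O(|v|^3).$$
Here $a_P$ is bounded below and has bounded derivatives, and the remainder has gradient $O(|v|^2)$. Hence $\phi_P+\log|v|$ and its gradient are uniformly bounded. It therefore suffices to prove the estimates for the functions $-\log|f_L-f_P|$, on a compact subset of $\mathbb D$.

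The function $\log(2/|f_L-f_P|)$ is positive and harmonic on $\mathbb D$. Harnack's gradient estimate gives the first inequality.

For the second, assume $P\ne Q$. Since the three plaques are disjoint, the holomorphic function
$$k=\frac{f_L-f_P}{f_L-f_Q}$$
omits $0$ and $1$ on $\mathbb D$. By hypothesis, $\log|k|$ is uniformly bounded at the point in question. Schottky's theorem and Cauchy's inequality then bound $k'/k$ there. ∎

**The variable cutoff.** Choose a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,+\infty]$. For $x\in\mathbb P^2$ and $t>\log(1/r_0)$, set
$$G(x,t)=e^{-t}+\int\chi(\phi_P(x)-t)\,d\mu(P).$$
This function is smooth, since the integrand equals $1$ near $P$ and vanishes where $\rho(x,P)\ge e^{-t}$. We have $\partial_tG<0$. Because $\mu$ has no atoms, $G(x,t)\to0$ as $t\to\infty$.

So for each $0<p<r_0$ there is a unique smooth function $t_p$ on $\mathbb P^2$ with
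$$G(x,t_p(x))=p.$$
It satisfies $t_p\ge\log(1/p)$. Differentiating in $x$ gives
$$\int\chi'(\phi_P-t_p)\,d(\phi_P-t_p)\,d\mu(P)=e^{-t_p}dt_p.\tag{5.1}$$

For $0<q<p<r_0$ we have $t_p<t_q$. Define
$$\alpha=\int\big[\chi(\phi_P-t_p)-\chi(\phi_P-t_q)\big]\,d^c\phi_P\,d\mu(P).$$
The bracket is nonnegative, and it vanishes unless $t_p\le\phi_P\le t_q+1$. Hence $\alpha$ is a smooth $1$-form on all of $\mathbb P^2$. Its differential is
$$d\alpha=\int\big[\chi(\phi_P-t_p)-\chi(\phi_P-t_q)\big]\,dd^c\phi_P\,d\mu(P)+R_p-R_q,\tag{5.2}$$
where
$$R_p=\int\chi'(\phi_P-t_p)\,d(\phi_P-t_p)\wedge d^c\phi_P\,d\mu(P).$$
By (5.1),
$$R_p=\int\chi'(\phi_P-t_p)\,d(\phi_P-t_p)\wedge d^c(\phi_P-t_p)\,d\mu(P)+e^{-t_p}\,dt_p\wedge d^ct_p.\tag{5.3}$$
In particular, $R_p$ is nonnegative on every leaf.

**The term $R_q$ tends to zero.** Fix $x\in X$ and restrict all forms to the tangent line of its leaf. Normalise norms so that $df\wedge d^cf=|df|^2\omega$ on this line.

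Equation (5.1) says that $dt_q$ is a weighted mean. It averages the covectors $d\phi_P$, with weights $\chi'(\phi_P-t_q)\,d\mu(P)$, and the zero covector, with weight $e^{-t_q}$. By (5.3), $R_q/\omega$ is the weighted sum of squared deviations from this mean. The mean minimises that sum. So for every covector $\xi$,
$$\frac{R_q}\omega\le\int\chi'(\phi_P-t_q)\,|d\phi_P-\xi|^2\,d\mu(P)+e^{-t_q}|\xi|^2.$$

Take $\xi=d\phi_Q$ for any plaque $Q$ with $t_q(x)\le\phi_Q(x)\le t_q(x)+1$. If there is no such plaque, take $\xi=0$. Lemma 7(b) and $t_q\ge\log(1/q)$ give
$$0\le\frac{R_q}\omega(x)\le C\,\mu\{P:\rho(x,P)\le q\}+C\,t_q(x)^2e^{-t_q(x)}.$$
The right side is uniformly bounded. It tends to zero as $q\to0$, since $\mu$ has no atoms. By dominated convergence,
$$\langle T,R_q\rangle\longrightarrow0.\tag{5.4}$$

**Conclusion.** Put $\beta_p(x)=\int\chi(\phi_P(x)-t_p(x))\,d\mu(P)$. Then $0\le\beta_q\le q$, and $\beta_p>0$ on the support of $T$. Since $T$ is closed, (5.2), (5.3) and Lemma 7(a) give
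$$0=\langle T,d\alpha\rangle\ge\langle T,\beta_p\,\omega\rangle-q\langle T,\omega\rangle-\langle T,R_q\rangle.$$
Fix $p$ and let $q\to0$. By (5.4) we obtain $\langle T,\beta_p\,\omega\rangle\le0$, a contradiction. ∎

If a plaque is an atom of a transverse invariant measure, its leaf has only finitely many plaques in each chart and is compact. Two distinct compact leaves would meet, by Bézout's theorem. Theorem C therefore shows that every nonzero transverse invariant measure on a lamination of $\mathbb P^2$ is carried by a single algebraic leaf.
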